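\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cJ}{{\mathcal J}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\hA}{\widehat A}
\newcommand{\hB}{\widehat B}
\newcommand{\tF}{\widetilde F}
\newcommand{\eps}{\epsilon}
\newcommand{\jz}{\langle z\rangle}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\WF}{\operatorname{WF}}
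\newcommand{\Lip}{\operatorname{Lip}}
\renewcommand{\Re}{\operatorname{Re}}

\title{Superexponential decay of correlations for Gibbs measures of Anosov flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that every smooth contact Anosov flow has H\"older Gibbs measures, arbitrarily close to Liouville measure, for which correlations of smooth observables decay faster than any exponential. More generally, the asymptotics of the correlations, and in particular the set of resonances, can be prescribed.
\end{abstract}

\section{Introduction}
\label{sec:intro}

For a hyperbolic map, smoother observables can decorrelate faster. The model case is a hyperbolic toral automorphism, where Fourier series give the rate $e^{-ckn}$ for $C^k$ observables and hence superexponential decay for $C^\infty$ observables. For hyperbolic flows and semiflows, exponential decay of correlations is known in many situations, see for instance~\cite{Dolgopyat98,Liverani04,TZ23}. In certain cases it has been strengthened to a spectral gap for the transfer operator by Tsujii~\cite{Tsujii08,Tsujii10,Tsujii12}, and to decay in H\"older norm by Melbourne, Paviato and Terhesiu~\cite{MPT}. In all of these results, the exponent stays bounded however many derivatives the observables have.

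This ceiling is not a defect of the proofs. For the geodesic flow on a closed hyperbolic surface with Liouville measure, no amount of smoothness gives a rate better than $e^{-t/2}$, see~\cite{DFG15,Ratner87}. Naud~\cite{Naud09} bounded the rate in terms of entropy for analytic expanding semiflows with analytic potentials. Jin and Zworski~\cite{JZ17} showed that every smooth Anosov flow has infinitely many Pollicott--Ruelle resonances in some vertical strip, so an invariant volume never mixes superexponentially. For contact flows with smooth potentials, the resonances form vertical bands~\cite{FT}. It is natural to suspect that the neutral direction imposes a speed limit on every flow. We know of no earlier example of a smooth flow on a compact manifold with a nonatomic invariant measure for which all smooth observables decorrelate superexponentially.

We show here that there is no such speed limit. Take any smooth contact Anosov flow, for example the geodesic flow on a closed negatively curved manifold. Theorem~\ref{thm:super} provides H\"older Gibbs measures, as close as we like to Liouville measure, for which $C^k$ observables decorrelate at rate $e^{-ckt}$ for every $k$, just as for a toral automorphism. This is a special case of Theorem~\ref{thm:main}, which says that, up to superexponential errors, every exponentially decaying symmetric invariant bilinear form that vanishes on constants is the covariance of a Gibbs measure. In particular, the resonances of Pollicott~\cite{Pollicott85} and Ruelle~\cite{Ruelle87}, understood as poles of Laplace transforms of correlation functions, can be any discrete set that is symmetric under conjugation and lies a positive distance to the left of the imaginary axis. (For maps, flexibility of the spectrum under a change of weight was studied by J\'ez\'equel~\cite{Jezequel20}.)

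The measures are obtained by weighting orbits with a weak interaction between pairs of distant times, tuned to cancel the natural correlations. This resembles the problem in statistical mechanics of finding a pair potential with given pair correlation~\cite{Koralov05}. The first main ingredient is a Calder\'on-type reproducing formula along the flow whose coefficients decay superexponentially. Its proof combines exponential mixing with high frequency estimates of the kind introduced in~\cite{DZ16,FS11}. The second is to place the interactions in disjoint blocks, as in a polymer model~\cite{GK71}, so that the weighted transfer operators satisfy an operator renewal equation. Such equations are due to Sarig~\cite{Sarig02} for maps and to Melbourne and Terhesiu~\cite{MT17} for flows, and they are also the basis of~\cite{MPT}.

Section~\ref{sec:setup} describes the class of flows and contains the statements of the results. The proofs are in Section~\ref{sec:proof}.

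\paragraph{Notation}
Both $f\ll g$ and $f=O(g)$ mean that $|f|\le Cg$ for a constant $C$. Such constants may depend on the flow and on fixed parameters such as a Sobolev exponent, but never on observables, times or frequencies. We write $z=a+ib\in\C$ and $\jz=1+|z|$.

\section{Setup and statement of the main results}
\label{sec:setup}

Let $M$ be a closed connected manifold of dimension $d$, and let $F_t:M\to M$ be a $C^\infty$ Anosov flow with generator $X$. We suppose that $F_t$ preserves a probability measure $m$ with smooth positive density, and we fix a Riemannian metric with volume $m$. Put $U_tv=v\circ F_t$. This is the transfer operator of the reversed flow.

\paragraph{Function spaces on $M$}
Observables are complex valued, and $\langle v,w\rangle=\int vw\,dm$ is the bilinear pairing. Let $\Lambda=(I+\Delta)^{1/2}$, where $\Delta\ge0$ is the Laplacian. For $k\in\Z$, the Sobolev space $H^k$ has norm $\|v\|_k=\|\Lambda^kv\|_{L^2}$. On each $H^k$, the norm of $U_t$ grows at most exponentially in $|t|$. Let
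\[
Pv=\int v\,dm,\qquad Q=I-P,\qquad H_0^k=QH^k,\qquad H_0^\infty=QC^\infty(M).
\]

\paragraph{Gibbs measures}
Let $\varphi^u=\frac{d}{dt}\big|_{t=0}\log|\det DF_t|_{E^u}|$, where $E^u$ is the unstable bundle. For a H\"older function $\psi:M\to\R$, the Gibbs measure $\mu_\psi$ is the unique equilibrium state for $\psi-\varphi^u$, see~\cite{BR75}. It is an ergodic invariant probability measure with full support, and $\mu_0=m$. Define
\[
\Cov_\psi(v,w)=\int vw\,d\mu_\psi-\int v\,d\mu_\psi\int w\,d\mu_\psi,
\qquad
\rho_{v,w}(t)=\Cov_\psi(v,U_tw).
\]

\paragraph{Spectral gap}
Our standing assumption is that there are a norm $\|\;\|_\cB$ on $C^\infty(M)$, an integer $q>\frac d2+1$ and $\sigma>0$ such that
\begin{equation} \label{eq:gap}
\begin{gathered}
\|v\|_{-q}\ll\|v\|_\cB\ll\|v\|_q,\qquad
\|vw\|_\cB\ll\|v\|_q\|w\|_\cB, \\
\|U_tQv\|_\cB\ll e^{-\sigma t}\|v\|_\cB\quad\text{for $t\ge0$}.
\end{gathered}
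\end{equation}
Using duality for negative times, it follows that
\begin{equation} \label{eq:mix}
\|U_tQv\|_{-q}\ll e^{-\sigma|t|}\|v\|_q\quad\text{for all $t\in\R$}.
\end{equation}

\begin{prop} \label{prop:contact}
Every $C^\infty$ contact Anosov flow satisfies~\eqref{eq:gap}, with $m$ the normalised contact volume.
\end{prop}

\begin{proof}
This is a reformulation of a theorem of Tsujii. In~\cite[Theorem~2.1 and Section~3.1]{Tsujii12}, he constructs a Hilbert space $\cH$ with $H^q\subset\cH\subset H^{-q}$ for some $q$, in which $C^\infty(M)$ is dense, and $t_0>0$ with the following properties. For $t\ge t_0$, the operator $v\mapsto g\,U_tv$ is bounded on $\cH$ for each $g\in C^\infty(M)$, and $U_t$ has essential spectral radius less than one.

Contact Anosov flows are mixing, so $U_{nt_0}Qv\to0$ in $H^{-q}$ for smooth $v$. Hence the finite rank spectral projection of $U_{t_0}Q$ associated with the eigenvalues of modulus at least one vanishes. The function $t\mapsto\|U_t\|_\cH$ is lower semicontinuous and submultiplicative, so by Baire's theorem it is locally bounded for large $t$. After increasing $t_0$, we have $\|U_tQ\|_\cH\ll e^{-\sigma t}$ for $t\ge t_0$, with $\sigma>0$. By the uniform boundedness principle, we can increase $q$ so that $\|g\,U_{t_0}v\|_\cH\ll\|g\|_q\|v\|_\cH$. Set
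\[
\|v\|_\cB=\sup\{\|g\,U_tv\|_\cH:\ t_0\le t\le3t_0,\ \|g\|_q\le1\}.
\]
The first line of~\eqref{eq:gap} holds because $H^q$ is an algebra. The second holds because $\|g\,U_tQv\|_\cH\ll e^{-\sigma t}\|g\|_q\|U_{t_0}v\|_\cH$ for $t\ge3t_0$.
\end{proof}

Our first result is the following.

\begin{thm} \label{thm:super}
Assume~\eqref{eq:gap}. There exist $c,\eta>0$ such that for every $\eps>0$ there is a potential $\psi$ with $\|\psi\|_{C^\eta}<\eps$, and constants $C_k>0$, for which
\[
\Big|\int v\,w\circ F_t\,d\mu_\psi-\int v\,d\mu_\psi\int w\,d\mu_\psi\Big|
\le C_k\,e^{-ckt}\|v\|_{C^k}\|w\|_{C^k}
\]
for all $k\ge1$, $v,w\in C^k(M)$ and $t\ge0$.
\end{thm}

For the general statement, we single out the obvious properties of $\Cov_\psi$.

\begin{defn} \label{def:form}
A \emph{correlation form} is a symmetric bilinear form $E$ on $C^\infty(M)$, real on real functions, such that $E(1,w)=0$ and $E(U_tv,U_tw)=E(v,w)$ for all $v,w,t$. For $\gamma>0$ and an integer $r\ge0$, let $\|E\|_{\gamma,r}\in[0,\infty]$ be the least constant such that
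\[
|E(v,U_tw)|\le\|E\|_{\gamma,r}\,e^{-\gamma|t|}\|v\|_r\|w\|_r
\quad\text{for all $v,w\in C^\infty(M)$, $t\in\R$}.
\]
The correlation forms with $\|E\|_{\gamma,r}<\infty$ make up a real Banach space $\cE_{\gamma,r}$. We call $E$ \emph{negligible} if there are $c,k_0>0$ such that $\|E\|_{ck,k}<\infty$ for all $k\ge k_0$.
\end{defn}

\begin{thm} \label{thm:main}
Assume~\eqref{eq:gap}, and let $E^*\in\cE_{\gamma,r}$ for some $\gamma,r$. There exists $\eta>0$ such that for every $\eps>0$ there is a potential $\psi$ with $\|\psi\|_{C^\eta}<\eps$ for which $\Cov_\psi-E^*$ is negligible. The constants $c,k_0$ in Definition~\ref{def:form} can be taken independent of $\eps$.
\end{thm}

\begin{cor} \label{cor:res}
Assume~\eqref{eq:gap} and let $a_0>0$. Each of the following can be achieved with an arbitrarily small H\"older potential $\psi$.
\begin{itemize}
\item[(a)] Let $\Omega=\overline\Omega\subset\{\Re z\le-a_0\}$ be a set, possibly empty, that is invariant under complex conjugation and has no accumulation points in $\C$. Then $\int_0^\infty e^{-zt}\rho_{v,w}(t)\,dt$ extends meromorphically to $\C$ for all $v,w\in C^\infty(M)$, and the set of points that are poles for some $v,w$ is exactly $\Omega$.
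\item[(b)] Let $\beta\in\R$. Then $\lim_{t\to\infty}t^{-\beta}e^{a_0t}\rho_{v,w}(t)$ exists for all $v,w\in C^\infty(M)$ and is nonzero for some $v,w$.
\end{itemize}
\end{cor}

\begin{rmk}
The linear growth of the exponent in Theorem~\ref{thm:super} is optimal. Indeed, $\|U_tw\|_{C^k}\ll e^{\lambda kt}\|w\|_{C^k}$ with $\lambda$ independent of $k$, and taking $v=U_tw$ shows that the exponent cannot exceed $\lambda k$.

Theorem~\ref{thm:main} has a converse. All H\"older Gibbs measures of smooth contact Anosov flows mix exponentially: see~\cite{TZ23} in dimension three and the preprints~\cite{Stoyanov,Wu} in general. So the theorem describes all possible covariances modulo negligible forms. We do not use these results.
\end{rmk}

\begin{rmk}
By~\cite{JZ17}, the measures in Theorem~\ref{thm:super} differ from $m$, so they are singular. Our exponent $\eta$ is small, and we do not know how regular the potential can be. Also, the results concern correlations of two observables only.
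\end{rmk}

\section{Proof of Theorem~\ref{thm:main}}
\label{sec:proof}

The argument has three stages. Subsection~\ref{sec:repr} establishes the reproducing formula. Subsection~\ref{sec:linear} uses it to solve the linearised problem. Subsection~\ref{sec:renewal} associates a Gibbs measure with each small interaction and computes its correlations. A contraction argument in Subsection~\ref{sec:end} then yields the results of Section~\ref{sec:setup}.

\subsection{A reproducing formula}
\label{sec:repr}

Let $S_N$ be the orthogonal projection onto the span of the nonconstant eigenfunctions of $\Lambda$ with eigenvalue at most $N$. It has rank $O(N^d)$. For $j\le k$ and $v\in H_0^k$,
\[
\|S_Nv\|_k\le N^{k-j}\|v\|_j,\qquad \|(I-S_N)v\|_j\le N^{j-k}\|v\|_k.
\]

We use the standard calculus of classical pseudodifferential operators~\cite[Section~18.1]{Hormander}. Let $\tF_t(x,\xi)=(F_tx,DF_t(x)^{-T}\xi)$ be the lifted flow on $T^*M$. The set $\Sigma=\{\xi(X)=0\}$ is the sum of two continuous invariant subbundles $\Sigma_+$ and $\Sigma_-$, where $\tF_t$ expands $\Sigma_\pm$ exponentially as $t\to\pm\infty$. Fix pseudodifferential operators $\Theta_\pm$ of order zero, with principal symbols in $[0,1]$, such that
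\[
\Theta_++\Theta_-=I,\qquad \WF(\Theta_\pm)\cap\Sigma_\mp=\emptyset.
\]

\begin{prop} \label{prop:micro}
There exist $\tau>0$ and a pseudodifferential operator $\chi$ of order zero such that, writing $\chi_\pm=\Theta_\pm\chi$, the following hold for all $k\ge1$.
\begin{itemize}
\item[(a)] $I-\chi=R_kX^k+R_k'$, where $R_k$ has order $-k$ and $R_k'$ is smoothing.
\item[(b)] $\chi_\pm U_{\pm\tau}\Theta_\mp$ is smoothing.
\item[(c)] $\limsup_{N\to\infty}\|\chi_\pm U_{\pm\tau}(I-S_N)\|_{H_0^k\to H^k}\le2^{-10k}$.
\end{itemize}
\end{prop}

\begin{proof}
The closed cone $\WF(\Theta_\pm)\cap\Sigma$ avoids $\Sigma_\mp$, and the complement of $\WF(\Theta_\mp)$ is a conic neighbourhood of $\Sigma_\pm$. Hence for $\tau$ large,
\begin{equation} \label{eq:cone}
|\tF_{\pm\tau}\xi|>2^{10}|\xi|,\qquad \tF_{\pm\tau}\xi\notin\WF(\Theta_\mp)
\end{equation}
for all $\xi\in\WF(\Theta_\pm)\cap\Sigma$. Choose $\chi$ with principal symbol in $[0,1]$, with $\WF(I-\chi)\cap\Sigma=\emptyset$, and with $\WF(\chi)$ so close to $\Sigma$ that~\eqref{eq:cone} holds on $\WF(\chi_\pm)$.

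Since $X^k$ is elliptic outside $\Sigma$, a parametrix gives~(a). Conjugation $R\mapsto U_tRU_{-t}$ pulls back principal symbols and wavefront sets by $\tF_t$, so~\eqref{eq:cone} gives~(b). For the same reason, $\Lambda^k\chi_\pm U_{\pm\tau}\Lambda^{-k}U_{\mp\tau}$ has order zero and principal symbol bounded by $2^{-10k}$. Its essential norm on $L^2$ is therefore at most $2^{-10k}$. As $U_\tau$ is unitary on $L^2$, this also bounds the essential norm of $\chi_\pm U_{\pm\tau}$ on $H^k$, and~(c) follows.
\end{proof}

\begin{cor} \label{cor:gate}
For each $k\ge1$, we have $\|\Theta_\pm U_{\pm t}Qv\|_k\ll e^{-\sigma t/2}\|v\|_{2k+q}$ for $t\ge0$.
\end{cor}

\begin{proof}
Let $l=2k+q$. By Proposition~\ref{prop:micro}(c), $\|\chi_+U_\tau f\|_l\le\frac12\|f\|_l+O(\|f\|_0)$. By parts~(a) and~(b), $\Theta_+U_\tau$ differs from $\chi_+U_\tau\Theta_++\Theta_+R_lU_\tau X^l$ by a smoothing operator. Since $U_t$ is unitary and commutes with $X$,
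\[
\|\Theta_+U_{t+\tau}v\|_l\le\tfrac12\|\Theta_+U_tv\|_l+O(\|v\|_l).
\]
Hence $\|\Theta_+U_tQv\|_l\ll\|v\|_l$ for $t\ge0$. Also $\|\Theta_+U_tQv\|_{-q}\ll e^{-\sigma t}\|v\|_q$ by~\eqref{eq:mix}. Now interpolate. The case of $\Theta_-$ is the same.
\end{proof}

The central step is to invert $X-z$ from the left, with no poles.

\begin{lemma} \label{lem:inverse}
There exist $c_0>0$ and linear operators $\hB(z):H_0^\infty\to H_0^\infty$, $z\in\C$, such that $z\mapsto\hB(z)v$ is entire with values in each $H^k$, $\overline{\hB(z)v}=\hB(\bar z)\bar v$, and
\[
\hB(z)(X-z)=I,\qquad
\|\hB(z)v\|_k\ll\jz^{11k}\|v\|_k\quad\text{for $k\ge1$, $|a|\le c_0k$}.
\]
\end{lemma}

\begin{proof}
All operators in this proof act on mean zero functions, and we suppress their dependence on $z$. Put $V_t=e^{-zt}U_t$ and $B_t=-\int_0^tV_s\,ds$, so that
\[
I-V_t=B_t(X-z).
\]
By~\eqref{eq:mix}, there is $C_0>0$ such that $S_{N^3}U_{\pm C_0\log N}S_{N^3}$ has norm at most $\frac12$ on $L^2$ for all $N\ge2$. Choose $c_0>0$ with $c_0C_0\le\frac12$ and $e^{c_0\tau}\le2$. The estimates below are for fixed $k\ge1$ and $|a|\le c_0k$. The operators themselves do not depend on~$k$.

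\smallskip\noindent\emph{Low frequencies.}
Let $N\ge2$, $S=S_{N^3}$ and $t=C_0\log N$. The operator
\[
J=SV_{-t}SV_tS=SU_{-t}SU_tS
\]
is independent of $z$ and has norm at most $\frac14$ on $L^2$. Define
\begin{align*}
Y_N^{\rm lo} & =(I-J)^{-1}\big\{(I-S+SV_{-t})(I-S+SV_t)-J\big\}, \\
B_N^{\rm lo} & =(I-J)^{-1}\big\{SB_{-t}+SV_{-t}SB_t\big\}.
\end{align*}
Direct computation gives $I-Y_N^{\rm lo}=B_N^{\rm lo}(X-z)$ and $Y_N^{\rm lo}S=0$. Since $\|V_{\pm t}\|_{L^2}\le N^{k/2}$,
\begin{equation} \label{eq:lo}
\|Y_N^{\rm lo}v\|_0\ll N^k\|(I-S)v\|_0\le N^{-2k}\|v\|_k,\qquad
\|B_N^{\rm lo}v\|_0\ll N^{2k}\|v\|_0.
\end{equation}

\smallskip\noindent\emph{High frequencies.}
Define
\[
Y^{\rm hi}=Q(\chi_+V_\tau+\chi_-V_{-\tau}+zR_1+R_1'),\qquad
B^{\rm hi}=Q(\chi_+B_\tau+\chi_-B_{-\tau}+R_1).
\]
Both have norm $O(\jz)$ on $H_0^k$, and $I-Y^{\rm hi}=B^{\rm hi}(X-z)$ by Proposition~\ref{prop:micro}(a). Now set
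\[
Y_N=Y^{\rm hi}(I-S_N+S_NY_N^{\rm lo}),\qquad
B_N'=B^{\rm hi}+Y^{\rm hi}S_NB_N^{\rm lo},
\]
so that $I-Y_N=B_N'(X-z)$. The operator $(zR_1+R_1')(I-S_N)$ has norm $O(\jz/N)$ on $H_0^k$, and by~\eqref{eq:lo} so does $Y^{\rm hi}S_NY_N^{\rm lo}$. Also $|e^{\pm z\tau}|\le2^k$. Hence by Proposition~\ref{prop:micro}(c), with operator norms on $H_0^k$,
\begin{equation} \label{eq:YN}
\|Y_N\|\le2^{-7k}+O(\jz/N),\qquad \|B_N'\|\ll\jz N^{3k}.
\end{equation}
(Bounded values of $N$ are absorbed in the implied constant.)

\smallskip\noindent\emph{Iteration.}
For $n\ge1$, let $g_n(z)=\exp(2^{-n}z^2)$ and $G_n=(1-g_n)I+g_nY_{2^n}$. Then $I-G_n=g_nB'_{2^n}(X-z)$, and so
\begin{equation} \label{eq:tele}
I-G_1\cdots G_n=\sum_{j=1}^nG_1\cdots G_{j-1}\,g_jB'_{2^j}\,(X-z).
\end{equation}
Since $|g_n|=\exp(2^{-n}(a^2-b^2))$, we have $|g_n|\jz2^{-n}\ll2^{-n/2}$ uniformly in the strip. By~\eqref{eq:YN}, $\|G_n\|\ll1$ for all $n$, and there is $n_0$ depending only on $k$ such that
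\[
|g_n|\le2,\qquad\|G_n\|\le|1-g_n|+2^{-5k}\le4\qquad\text{for $n\ge n_0$}.
\]
Moreover, $|1-g_n|\le2^{-5k}$ and hence $\|G_n\|\le2^{-4k}$ for $n\ge n_1$, where $n_1=2\log_2\jz+O(1)$. It follows that $G_1\cdots G_n\to0$, and that
\[
\hB(z)=\sum_{j=1}^\infty G_1\cdots G_{j-1}\,g_jB'_{2^j}
\]
converges locally uniformly in the strip, with $\|\hB(z)\|\ll\jz4^{n_1}2^{3kn_1}\ll\jz^{11k}$. By~\eqref{eq:tele}, $\hB(z)(X-z)=I$. Each term is entire and $k$ is arbitrary, so $\hB(z)v$ is smooth and entire for $v\in H_0^\infty$. To obtain the symmetry under conjugation, average $\hB(z)v$ with $\overline{\hB(\bar z)\bar v}$.
\end{proof}

We call an operator \emph{real} if it preserves real functions.

\begin{lemma} \label{lem:repr}
There is a real linear operator $A:C^\infty(M)\to H_0^\infty$ with $A1=0$ such that
\begin{itemize}
\item[(a)] $\|AU_sv\|_k\ll e^{-c_0k|s|}\|v\|_{30k}$ for each $k\ge1$ and all $s\in\R$;
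\item[(b)] $Qv=\int_\R U_{-s}AU_sv\,ds$, where the integral converges absolutely in every $H^k$;
\item[(c)] for each $z\in\C$, the operator $v\mapsto\int_\R e^{-zs}AU_sv\,ds$ is nonzero.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\hA(z)=Q-(X-z)\hB(z)Q$. Then $\hA(z)(X-z)=0$, so
\[
\hA(z)X^j=z^j\hA(z),\qquad \hA(z)U_s=e^{zs}\hA(z).
\]
For $|a|\le c_0k$, Lemma~\ref{lem:inverse} gives $\|\hA(z)v\|_{k-1}\ll\jz^{11k+1}\|v\|_k$. Applying this also to $X^{11k+3}v$, we obtain
\begin{equation} \label{eq:hA}
\|\hA(z)v\|_{k-1}\ll\jz^{-2}\|v\|_{15k}\quad\text{for $|a|\le c_0k$}.
\end{equation}
Define the real operator $Av=\frac1{2\pi}\int_\R\hA(ib)v\,db$. Then
\begin{equation} \label{eq:AU}
AU_sv=\frac1{2\pi}\int_\R e^{ibs}\hA(ib)v\,db.
\end{equation}
Shifting the contour to $a=\pm c_0k$ and using~\eqref{eq:hA} with $k+1$ in place of $k$ proves~(a). Since $k$ is arbitrary, the integral in~(b) converges in every Sobolev space.

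Let $v,w\in H_0^\infty$. By~\eqref{eq:mix},~\eqref{eq:hA} and~\eqref{eq:AU}, Fubini's theorem gives
\[
\int_\R\langle U_{-s}AU_sv,w\rangle\,ds
=\frac1{2\pi}\int_\R\int_\R e^{ibs}\langle\hA(ib)v,U_sw\rangle\,ds\,db.
\]
For smooth $f$, the function $e^{ibs}\langle(X-ib)f,U_sw\rangle=-\frac d{ds}\big(e^{ibs}\langle f,U_sw\rangle\big)$ has integral zero. Hence $\hA(ib)v$ can be replaced by $v$ in the inner integral. As $s\mapsto\langle v,U_sw\rangle$ is a Schwartz function, the result is $\langle v,w\rangle$ by Fourier inversion. This proves~(b).

By~\eqref{eq:AU} and analytic continuation, the operator in~(c) is $\hA(z)$. If $\hA(z_0)=0$, then $X-z_0$ maps $H_0^\infty$ onto itself. Writing $v=(X-z_0)^nv_n$, we see that $\hA(z)v=(z-z_0)^n\hA(z)v_n$ vanishes to infinite order at $z_0$. Thus $A=0$, contradicting~(b).
\end{proof}

We also need to approximate $A$ by smoothing operators.

\begin{prop} \label{prop:approx}
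There exist an integer $r_1\ge q$, a constant $C_1>0$, and real linear operators $A_n$, $n\ge1$, with $A_n1=0$, such that $\|A_nv\|_0\ll e^{C_1n}\|v\|_{-q}$ and
\[
\|AU_sv\|_0\ll e^{-\sigma|s|/2}\|v\|_{r_1},\qquad
\|(A-A_n)U_sv\|_0\ll e^{-n}e^{-\sigma|s|/2}\|v\|_{r_1}.
\]
\end{prop}

\begin{proof}
By Lemma~\ref{lem:repr}(a), there is $l\ge1$ with $\|AU_sf\|_0\ll e^{-(\sigma+2)|s|}\|f\|_l$. Let $r_1=2(l+1)+q$ and
\[
\Gamma=Q(\Theta_+-U_{-1}\Theta_+U_1)Q=-Q(\Theta_--U_{-1}\Theta_-U_1)Q.
\]
Applying Corollary~\ref{cor:gate} to the first expression when $s\ge0$ and to the second when $s\le0$, we get $\|\Gamma U_sv\|_{l+1}\ll e^{-\sigma|s|/2}\|v\|_{r_1}$. By telescoping,
\[
\sum_{|j|\le n}AU_{-j}\Gamma U_j=A-AU_n\Theta_-U_{-n}Q-AU_{-n-1}\Theta_+U_{n+1}Q.
\]
Hence $Av=\sum_{j\in\Z}AU_{-j}\Gamma U_jv$ in $L^2$ for smooth $v$. Define
\[
A_n=\sum_{|j|\le n}AU_{-j}S_{e^n}\Gamma U_j.
\]
For $|j|\le n$, the norms of $U_j:H^{-q}\to H^{-q}$ and $S_{e^n}:H^{-q}\to H^l$ are at most exponential in $n$. This gives the bound for $A_n$. Also
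\[
\|(A-A_n)U_sv\|_0\ll\sum_{j\in\Z}e^{-(\sigma+2)|j|}\big(1_{\{|j|>n\}}+e^{-n}\big)e^{-\sigma|s+j|/2}\|v\|_{r_1},
\]
which is $O(e^{-n}e^{-\sigma|s|/2}\|v\|_{r_1})$. Since $A$ is real, we may replace $A_n$ by its real part.
\end{proof}

\subsection{From correlation forms to interactions}
\label{sec:linear}

Decreasing $\gamma$ and increasing $r$ only enlarges $\cE_{\gamma,r}$, so from now on we fix
\[
0<\gamma\le\sigma/100,\qquad r\ge r_1.
\]

The projective tensor product $H_0^q\widehat\otimes H_0^q$ consists of the sums $\sum_if_i\otimes g_i$, normed by the infimum of $\sum_i\|f_i\|_q\|g_i\|_q$ over all representations. Its elements are $C^1$ functions on $M\times M$. An \emph{interaction} is an element $K=(K_t)_{t\ge1}$ of the complex Banach space $\cK=L^1([1,\infty),H_0^q\widehat\otimes H_0^q)$. We write
\[
\|K\|=\int_1^\infty\|K_t\|\,dt,\qquad \|K\|_*=\int_1^\infty e^{\gamma t/2}\|K_t\|\,dt,
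\]
and $K_t[v,w]=\iint K_t(x,y)v(x)w(y)\,dm(x)\,dm(y)$. By~\eqref{eq:mix},
\begin{equation} \label{eq:K}
|K_t[U_sv,U_{s'}w]|\ll\|K_t\|e^{-\sigma(|s|+|s'|)}\|v\|_q\|w\|_q.
\end{equation}
The \emph{response} of $K$ is the symmetric invariant bilinear form
\[
\cR K(v,w)=\int_1^\infty\!\!\int_\R K_t[U_sv,U_{s-t}w]\,ds\,dt+(v\leftrightarrow w),
\]
where $(v\leftrightarrow w)$ stands for the previous term with $v$ and $w$ exchanged.

\begin{lemma} \label{lem:linear}
For every $\eps>0$, there is a linear map $\cS$ from $\cE_{\gamma,r}$ to the real interactions such that $\|\cS E\|_*\le\eps\|E\|_{\gamma,r}$ and $E-\cR\cS E$ is negligible, with constants $c,k_0$ independent of $\eps$ and $E$.
\end{lemma}

\begin{proof}
Suppose that $\|E\|_{\gamma,r}\le1$. Insert Lemma~\ref{lem:repr}(b) in both arguments of $E$. By invariance and symmetry,
\begin{equation} \label{eq:E}
E(v,w)=\int_0^\infty\!\!\int_\R E(AU_sv,U_tAU_{s-t}w)\,ds\,dt+(v\leftrightarrow w).
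\end{equation}
Let $C_2=2r+2d+2C_1(2r+1)$ and $\delta=\gamma/(4C_2)$. For a parameter $t_*\ge1$, define
\[
E_t(f,g)=1_{\{t\ge t_*\}}E(S_{e^{\delta t}}f,U_tS_{e^{\delta t}}g),
\]
so that
\begin{equation} \label{eq:Et}
|E_t(f,g)|\le e^{-(\gamma-2r\delta)t}\|f\|_0\|g\|_0.
\end{equation}
The low frequency part of $E$ is the correlation form
\[
E^{\rm lo}(v,w)=\int_{t_*}^\infty\!\!\int_\R E_t(AU_sv,AU_{s-t}w)\,ds\,dt+(v\leftrightarrow w).
\]

First we show that $E-E^{\rm lo}$ is negligible. For $k\ge2r$, $t\ge0$ and $f,g\in H_0^\infty$,
\[
|E(f,U_tg)-E_t(f,g)|\le Ce^{-\delta kt/2}\|f\|_k\|g\|_k,
\]
where $C$ depends on $k$ and $t_*$. Let $c_1=\min\{c_0,\delta/2\}$. By~\eqref{eq:E} and Lemma~\ref{lem:repr}(a), $|(E-E^{\rm lo})(v,U_hw)|$ is at most a constant times
\[
\|v\|_{30k}\|w\|_{30k}\sum_\pm\int_0^\infty\!\!\int_\R e^{-c_1k(t+|s|+|s-t\pm h|)}\,ds\,dt.
\]
Since $t+|s|+|s-t\pm h|\ge|h|$, the integrals are $O(e^{-c_1k|h|/2})$. Hence $E-E^{\rm lo}$ is negligible with $c=c_1/120$ and $k_0=60r$.

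Next we approximate $E^{\rm lo}$ by a response. From here on, implied constants are independent of $t_*$. Let $n=n(t)=\lceil(2r+1)\delta t\rceil$, and define a real interaction $K=K(E)$ by
\[
K_t[v,w]=E_t(A_nv,A_nw).
\]
Explicitly, $K_t=\sum_{i,j}E_t(e_i,e_j)\,A_n'e_i\otimes A_n'e_j$, where $\{e_i\}$ is a real orthonormal basis for the range of $S_{e^{\delta t}}$ and $A_n':L^2\to H_0^q$ is the transpose of $A_n$. There are $O(e^{2d\delta t})$ terms. By~\eqref{eq:Et} and Proposition~\ref{prop:approx}, $\|K_t\|\ll e^{-(\gamma-C_2\delta)t}=e^{-3\gamma t/4}$. As $K_t=0$ for $t<t_*$,
\begin{equation} \label{eq:Ksmall}
\|K(E)\|_*\ll e^{-\gamma t_*/4}.
\end{equation}

Let $\cJ E=E^{\rm lo}-\cR K(E)$. Again by~\eqref{eq:Et} and Proposition~\ref{prop:approx},
\[
|E_t(AU_sv,AU_{s'}w)-K_t[U_sv,U_{s'}w]|\ll e^{-(\gamma+\delta)t}e^{-\sigma(|s|+|s'|)/2}\|v\|_r\|w\|_r.
\]
Since $\int_\R e^{-\sigma(|s|+|s-t\pm h|)/2}\,ds\ll e^{-\gamma|t\mp h|}\le e^{\gamma t}e^{-\gamma|h|}$, integration over $t\ge t_*$ gives $\|\cJ E\|_{\gamma,r}\ll e^{-\delta t_*}$. So for $t_*$ large, the linear operator $\cJ$ has norm at most $\frac12$ on $\cE_{\gamma,r}$. We have shown that
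\[
(I-\cJ)E-\cR K(E)=E-E^{\rm lo}
\]
is negligible for every $E\in\cE_{\gamma,r}$. By~\eqref{eq:Ksmall}, the map $\cS E=K((I-\cJ)^{-1}E)$ has the required properties when $t_*$ is large enough.
\end{proof}

\subsection{Operator renewal equation}
\label{sec:renewal}

Let $\cB$ be the completion of $C^\infty(M)$ in the norm from~\eqref{eq:gap}. The operators $U_t$, $t\ge0$, are uniformly bounded and strongly continuous on $\cB$. Functions in $H^q$ act on $\cB$ by multiplication, and $m$ defines an element of $\cB^*$. In this subsection, operator norms are taken on $\cB$, integrals of operators are strong integrals, and implied constants are independent of $K$.

Let $K\in\cK$ and $\omega_t(x)=K_t(F_tx,F_{2t}x)$. A \emph{block} is a time interval $[s,s+3t]$ with $t\ge1$, and its weight is $\omega_t\circ F_s$. Thus the interaction couples the ends of the middle third, and the outer thirds separate it from other blocks. Given $p\in\C$ and $L\ge0$, define
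\[
Z_L=\sum_{n\ge0}\int e^{-p(L-3t_1-\dots-3t_n)}\prod_{i=1}^n\omega_{t_i}\circ F_{s_i}\,ds_1\,dt_1\cdots ds_n\,dt_n.
\]
The integral is over all families of $n$ disjoint blocks $[s_i,s_i+3t_i]\subset[0,L]$ listed from left to right, and the term $n=0$ is $e^{-pL}$. The sum is finite. Put $Z_L=0$ for $L<0$, and define
\[
T_Lf=Z_L\,U_Lf,\qquad W_tf=\omega_t\,U_{3t}f.
\]

The next estimate says that a block has little effect unless there is an observable near each of the two coupled times.

\begin{prop} \label{prop:block}
Let $\|v\|_q,\|w\|_q\le1$ and $0\le u\le u'\le3t$. Then
\begin{itemize}
\item[(a)] $\|(U_uv)\,W_t\|\ll e^{-\sigma t/4}\|K_t\|$, and in particular $\|W_t\|\ll e^{-\sigma t/4}\|K_t\|$;
\item[(b)] $\big\|(U_uv)(U_{u'}w)\,W_t-K_t[U_{u-t}v,U_{u'-2t}w]\,P\big\|\ll e^{-\sigma t/4}\|K_t\|$.
\end{itemize}
\end{prop}

\begin{proof}
Part~(a) is the case $w=1$ of~(b). For~(b), we may suppose that $K_t=f\otimes g$ with $f,g\in H_0^q$ of norm one. The times $t,2t,u,u'$ cut $[0,3t]$ into five intervals. The operator $(U_uv)(U_{u'}w)W_t$ is the product of the corresponding five operators $U_s$, $s\ge0$, alternating with multiplications by $f,g,v,w$ at the times $t,2t,u,u'$ respectively. Every factor has norm $O(1)$.

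Suppose that $|u-t|<t/4$ and $|u'-2t|<t/4$. Then the first, third and fifth intervals have length at least $t/2$. Replacing these three operators $U_s$ by $P$ produces an error $O(e^{-\sigma t/2})$, and leaves $\langle f,U_{u-t}v\rangle\langle g,U_{u'-2t}w\rangle P$, as required.

Otherwise, the scalar in~(b) is $O(e^{-\sigma t/4})$ by~\eqref{eq:K}. Moreover, since $u\le u'$, one of the times $t,2t$ is at distance at least $t/4$ from both $u$ and $u'$. So the product contains a factor $U_sfU_{s'}$ or $U_sgU_{s'}$ with $s,s'\ge t/4$, where $f$ and $g$ denote multiplication operators. This factor has norm $O(e^{-\sigma t/4})$ by~\eqref{eq:gap}, because $PfP=PgP=0$.
\end{proof}

\begin{prop} \label{prop:renewal}
There exist $\eps_0>0$ and holomorphic functions $p=p(K)\in\C$, $\phi=\phi(K)\in\cB$, $\ell=\ell(K)\in\cB^*$ on $\{\|K\|<\eps_0\}$ with the following properties. We have $|p|+\|\phi-1\|_\cB+\|\ell-m\|_{\cB^*}\ll\|K\|$, and $p$ is real when $K$ is real. With this value of $p$ and $\Pi f=\ell(f)\phi$,
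\begin{equation} \label{eq:T}
\|T_L-\Pi\|\ll e^{-2\gamma L}\quad\text{for all $L\in\R$}.
\end{equation}
\end{prop}

\begin{proof}
The estimate is trivial for $L<0$, so we work with functions and convolutions on $[0,\infty)$. Let $D(u)=e^{-pu}U_u$ and $W(u)=\frac13W_{u/3}1_{\{u\ge3\}}$. Decomposing according to the first block gives the renewal equation
\begin{equation} \label{eq:renewal}
T=D+D*W*T.
\end{equation}
Hence $T=\sum_{n\ge0}D*(W*D)^{*n}$.

Write $|G|=\int_0^\infty e^{2\gamma u}\|G(u)\|\,du$. This norm is submultiplicative under convolution. By Proposition~\ref{prop:block}(a), $|W|\ll\|K\|$. Split $D=e_pP+D_1$, where $e_p(u)=e^{-pu}$ and $D_1=DQ$. For $|p|\le\sigma/2$, we have $\|D_1(u)\|\ll e^{-\sigma u/2}$. So for $\eps_0$ small, the series
\[
G=W+W*D_1*W+W*D_1*W*D_1*W+\cdots
\]
converges, depends holomorphically on $(p,K)$, and satisfies $|G|\ll\|K\|$. Define a scalar function $y$ by $PG(u)P=y(u)P$. Grouping the terms of $T$ according to the occurrences of $e_pP$, we find that
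\begin{equation} \label{eq:resum}
T=D_1+D_1*G*D_1+(\delta_0+D_1*G)*(\theta P)*(\delta_0+G*D_1),
\end{equation}
where $\delta_0$ is the identity for convolution and $\theta=e_p+e_p*y*\theta$. Equivalently, $\theta(0)=1$ and $\theta'=-p\theta+y*\theta$.

Since $\int_0^\infty y=O(\|K\|)$, Rouch\'e's theorem shows that for $\eps_0$ small the equation $p=\int_0^\infty y$ has exactly one solution with $|p|<\sigma/2$, and that it is simple. This solution is holomorphic in $K$, is $O(\|K\|)$, and by uniqueness is real for real $K$.

Let $y_1(u)=\int_u^\infty y$, so $|y_1|\ll\|K\|$. Then $(y_1*\theta)'=p\theta-y*\theta=-\theta'$, and hence $\theta+y_1*\theta=1$. Therefore $\theta(u)=1+\int_0^uy_2$, where $y_2=\sum_{n\ge1}(-y_1)^{*n}$ satisfies $|y_2|\ll\|K\|$. In particular, $\theta(u)=\theta_\infty+O(e^{-2\gamma u})$ with $\theta_\infty=1+O(\|K\|)$. Substituting in~\eqref{eq:resum} gives~\eqref{eq:T} with
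\[
\phi=\theta_\infty\Big(I+\int_0^\infty D_1*G\Big)1,\qquad
\ell=m\circ\Big(I+\int_0^\infty G*D_1\Big). \qedhere
\]
\end{proof}

From now on $p=p(K)$. Let $\zeta=\zeta(K)=\ell(1)\,m(\phi)$, and shrink $\eps_0$ so that $|\zeta-1|\le\frac12$.

\begin{lemma} \label{lem:corr}
For $\|K\|<\eps_0$ and $v\in C^\infty(M)$, the limit
\begin{equation} \label{eq:nu}
\nu_K(v)=\lim_{L,L'\to\infty}\zeta^{-1}\int v\circ F_L\;Z_{L+L'}\,dm
\end{equation}
exists and defines a flow-invariant linear functional with $\nu_K(1)=1$. Define $\cN(K)$ by
\begin{equation} \label{eq:N}
\nu_K(vw)-\nu_K(v)\nu_K(w)=\zeta\,\cR K(v,w)+\cN(K)(v,w).
\end{equation}
On the set of real interactions with $\|K\|\le\eps_0/2$, the maps $K\mapsto\cN(K)\in\cE_{\gamma,r}$ and $K\mapsto\zeta^{-1}\in\R$ are bounded and Lipschitz.
\end{lemma}

\begin{proof}
Suppose that $\|v\|_q,\|w\|_q\le1$. In a family of blocks, the time $L$ lies either in no block, or in a block $[L-u,L+u']$ with $u+u'=3t$. Hence
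\[
(U_Lv)\,T_{L+L'}=\int T_{L-u}\,\Xi^v(du,du')\,T_{L'-u'},
\]
where $\Xi^v$ is an operator valued measure on $[0,\infty)^2$. It consists of an atom at $(0,0)$, equal to multiplication by $v$, together with the image of $(U_uv)W_t\,1_{\{0\le u\le3t\}}\,du\,dt$ under $(u,t)\mapsto(u,3t-u)$. By Proposition~\ref{prop:block}(a) and since $6\gamma<\sigma/4$,
\begin{equation} \label{eq:Xi}
\int e^{2\gamma(u+u')}\|\Xi^v(du,du')\|\ll1.
\end{equation}
Let $\Xi^v_{\rm tot}$ be the total mass. Applying the operators to the constant function $1$, integrating, and using~\eqref{eq:T}, we see that the limit~\eqref{eq:nu} exists and equals $\ell(\Xi^v_{\rm tot}\phi)$. It is holomorphic in $K$. Invariance is clear from~\eqref{eq:nu}, and $\nu_K(1)=1$ because $\int Z_L\,dm=m(T_L1)\to\zeta$.

Now let $h\ge0$, and decompose in the same way at the two times $L$ and $L+h$. Separating the families in which they lie in the same block, we obtain $\nu_K(v\,U_hw)=I_1+I_2$, where
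\begin{align*}
I_1 & =\iint\ell\big(\Xi^v(du_1,du_1')\,T_{h-u_1'-u_2}\,\Xi^w(du_2,du_2')\,\phi\big), \\
I_2 & =\int_{\max\{1,h/3\}}^\infty\int_0^{3t-h}\ell\big((U_uv)(U_{u+h}w)\,W_t\phi\big)\,du\,dt.
\end{align*}
By~\eqref{eq:T} and~\eqref{eq:Xi},
\[
I_1=\ell(\Xi^v_{\rm tot}\,\Pi\,\Xi^w_{\rm tot}\phi)+O(e^{-2\gamma h})=\nu_K(v)\nu_K(w)+O(e^{-2\gamma h}).
\]
In $I_2$, we apply Proposition~\ref{prop:block}(b) and substitute $s=u-t$. Since $\ell(P\phi)=\zeta$, and $te^{-\sigma t/4}\ll e^{-\gamma h}$ for $3t\ge h$,
\[
I_2=\zeta\int_1^\infty\!\!\int_\R1_{\{s\ge-t,\;s-t+h\le t\}}K_t[U_sv,U_{s-t+h}w]\,ds\,dt+O(e^{-\gamma h}).
\]
Where the indicator function vanishes, $|s|+|s-t+h|\ge\max\{t,|t-h|\}\ge h/2$. So by~\eqref{eq:K}, removing it costs $O(e^{-\sigma h/4})$. The exchanged term in $\cR K(v,U_hw)$ has integrand $K_t[U_{s+h}w,U_{s-t}v]$, and it is $O(e^{-\sigma h/2})$ since $|s+h|+|s-t|\ge h$. Thus $I_2=\zeta\,\cR K(v,U_hw)+O(e^{-\gamma h})$.

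We have shown that $|\cN(K)(v,U_hw)|\ll e^{-\gamma|h|}$ for $h\ge0$, uniformly on the complex ball $\{\|K\|<\eps_0\}$. The case $h<0$ follows by symmetry and invariance. For fixed $v,w,h$, this expression is holomorphic in $K$, so by Cauchy's estimate it has Lipschitz constant $O(e^{-\gamma|h|})$ on $\{\|K\|\le\eps_0/2\}$. The same argument applies to $\zeta^{-1}$. When $K$ is real, so are $Z_L$ and $\zeta$, and $\cN(K)$ is a correlation form. As $r\ge q$, the proof is complete.
\end{proof}

\begin{lemma} \label{lem:gibbs}
There exists $\eta>0$ such that if $K$ is real and $\|K\|_*$ is sufficiently small, then $\nu_K=\mu_\psi$ for a potential $\psi$ with $\|\psi\|_{C^\eta}\ll\|K\|_*$.
\end{lemma}

\begin{proof}
Write $\psi_L=\int_0^L\psi\circ F_s\,ds$. We define $\psi$ as a solution of
\begin{equation} \label{eq:psi}
\psi=-p+\int_1^\infty\omega_t\,e^{-\psi_{3t}}\,dt.
\end{equation}
Choose $\lambda>0$ with $\Lip F_t\le e^{\lambda t}$ for $t\ge0$, and $\eta\in(0,1)$ with $\eta\lambda\le\gamma/64$. Then $\|\omega_t\|_{C^\eta}\ll e^{2\eta\lambda t}\|K_t\|$. On the ball $\|\psi\|_{C^\eta}\le\gamma/24$, the map $\psi\mapsto e^{-\psi_{3t}}\in C^\eta$ has supremum and Lipschitz constant $O(t^2e^{(\gamma/8+6\eta\lambda)t})$. Since $\gamma/8+8\eta\lambda\le\gamma/4$, the right-hand side of~\eqref{eq:psi} has supremum and Lipschitz constant $O(\|K\|_*)$ on this ball. Hence there is a real solution with $\|\psi\|_{C^\eta}\ll\|K\|_*$.

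We claim that
\begin{equation} \label{eq:Z}
\tfrac12\le Z_Le^{-\psi_L}\le\tfrac32\quad\text{for all $L\ge0$}.
\end{equation}
Fix $x\in M$ and let $f(u)=Z_u(F_{-u}x)$. Applying~\eqref{eq:renewal} to the constant function $1$ gives, for $u\ge0$,
\[
f(u)=e^{-pu}+\int_0^ue^{-p(u-s)}\int_1^\infty\omega_t(F_{-s}x)f(s-3t)\,dt\,ds.
\]
Let $g(u)=f(u)\exp(-\psi_u(F_{-u}x))$. Then $g=0$ on $(-\infty,0)$, $g(0)=1$, and $g$ is locally absolutely continuous on $[0,\infty)$. Differentiating and using~\eqref{eq:psi},
\[
g'(u)=\int_1^\infty(\omega_te^{-\psi_{3t}})(F_{-u}x)\,\big(g(u-3t)-g(u)\big)\,dt.
\]
Since $\int_0^L|g(u-3t)-g(u)|\,du\le3t\big(1+\int_0^L|g'|\big)$, it follows that
\[
\int_0^L|g'|\ll\|K\|_*\Big(1+\int_0^L|g'|\Big).
\]
For $\|K\|_*$ small, this forces $\int_0^L|g'|\le\frac12$, proving~\eqref{eq:Z}.

In particular $Z_L>0$, so $\nu_K$ is an invariant probability measure. For a H\"older function $v:M\to\R$, let $\cP(v)$ be the topological pressure of $v-\varphi^u$. By the volume lemma of Bowen and Ruelle~\cite{BR75},
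\[
\cP(v)=\lim_{L\to\infty}\frac1L\log\int e^{v_L}\,dm.
\]
Since $\int Z_L\,dm\to\zeta>0$, it follows from~\eqref{eq:Z} that $\cP(\psi)=0$. Let $m_L$ be the probability measure proportional to $Z_L\,dm$. For real $v\in C^\infty(M)$, by~\eqref{eq:Z}, Jensen's inequality and~\eqref{eq:nu},
\[
\cP(\psi+v)=\lim_{L\to\infty}\frac1L\log\int e^{v_L}\,dm_L
\ge\lim_{L\to\infty}\frac1L\int v_L\,dm_L=\nu_K(v).
\]
The function $s\mapsto\cP(\psi+sv)$ is differentiable at $0$ with derivative $\int v\,d\mu_\psi$, because the equilibrium state is unique and entropy is upper semicontinuous. Applying the last inequality to $sv$ and letting $s\to0$ from both sides gives $\nu_K(v)=\int v\,d\mu_\psi$.
\end{proof}

\subsection{Choosing the interaction}
\label{sec:end}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:corr}, the map
\[
E(K)=\zeta(K)^{-1}\big(E^*-\cN(K)\big)
\]
is bounded and Lipschitz from the real interactions with $\|K\|\le\eps_0/2$ into $\cE_{\gamma,r}$. Let $\cS$ be given by Lemma~\ref{lem:linear}. For $\eps$ small, $K\mapsto\cS E(K)$ is a contraction of this closed ball. Its fixed point $K$ satisfies $\|K\|_*\ll\eps$. By Lemma~\ref{lem:gibbs}, $\nu_K=\mu_\psi$ with $\|\psi\|_{C^\eta}\ll\eps$. By~\eqref{eq:N},
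\[
\Cov_\psi-E^*=\zeta\,\cR K+\cN(K)-E^*=\zeta\big(\cR\cS E(K)-E(K)\big),
\]
which is negligible by Lemma~\ref{lem:linear}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:super}]
Take $E^*=0$ in Theorem~\ref{thm:main}. Since $\|v\|_k\ll\|v\|_{C^k}$, this gives the estimate for $k\ge k_0$. Mollifying the observables then gives exponential decay for $C^1$ observables, at a rate depending only on $c$ and $k_0$. After decreasing $c$, this covers $1\le k<k_0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:res}]
For real $f\in L^2$, let $\alpha_v(s)=\langle AU_sv,f\rangle$. By Lemma~\ref{lem:repr}(a), $\alpha_v$ decays superexponentially for smooth $v$, so $\widehat\alpha_v(z)=\int_\R e^{-zs}\alpha_v(s)\,ds$ is entire and bounded on vertical strips. By Lemma~\ref{lem:repr}(c) and Baire's theorem, we can choose $f$ so that the functional $v\mapsto\widehat\alpha_v(z)$ is nonzero for all $z$ in any given countable set. If $\kappa:\R\to\R$ is even, continuous and exponentially decaying, then
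\[
E^*(v,w)=\iint\kappa(s-s')\alpha_v(s)\alpha_w(s')\,ds\,ds'
\]
is a correlation form, and
\begin{equation} \label{eq:kappa}
E^*(v,U_tw)=\iint\kappa(t+s-s')\alpha_v(s)\alpha_w(s')\,ds\,ds'.
\end{equation}
By Lemma~\ref{lem:repr}(a), $E^*\in\cE_{\gamma,r}$ for some $\gamma,r$. So by Theorem~\ref{thm:main}, there is an arbitrarily small potential for which $\rho_{v,w}(t)-E^*(v,U_tw)$ decays superexponentially for all smooth $v,w$.

For~(a), take $\kappa(t)=\sum_{z\in\Omega}c_ze^{z|t|}$, where $c_z=c_{\bar z}>0$ and $\sum c_z\le1$. For each $R>0$, we have $\kappa(t)=\sum_{\Re z>-R}c_ze^{zt}+O(e^{-Rt})$ for all $t\in\R$. By~\eqref{eq:kappa}, for fixed $v,w$,
\[
\rho_{v,w}(t)=\sum_{z\in\Omega,\ \Re z>-R}c_z\,\widehat\alpha_v(-z)\,\widehat\alpha_w(z)\,e^{zt}+O_{v,w}(e^{-Rt}),\qquad t\ge0,
\]
and the coefficients are absolutely summable. Hence the Laplace transform is meromorphic on $\C$, with at most simple poles, all in $\Omega$, and with residue $c_z\widehat\alpha_v(-z)\widehat\alpha_w(z)$ at $z$. Choosing $f$ for the countable set $\Omega\cup(-\Omega)$ makes each residue nonzero for some $v,w$.

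For~(b), take $\kappa(t)=(1+|t|)^\beta e^{-a_0|t|}$ and choose $f$ for the set $\{\pm a_0\}$. By~\eqref{eq:kappa} and dominated convergence, the limit in~(b) is $\widehat\alpha_v(a_0)\widehat\alpha_w(-a_0)$.
\end{proof}

\end{document}
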